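\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\begin{document}

\title{Inverse scattering transform for the nonstationary Schr\"odinger
equation with line solitons and large perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Potentials of the nonstationary Schr\"odinger operator given by $N$ line
solitons plus a localized perturbation of arbitrary size are considered. Jost
solutions are constructed, their cuts are located and their completeness is
proved. Spectral data are introduced on a contour that goes around all
singularities, and are shown to evolve linearly under the KPI equation. We
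prove that the corresponding nonlocal Riemann--Hilbert problem has exactly one
solution at every point of space and time. This reduces the Cauchy problem for
such data to a linear problem, without small norm or genericity assumptions.
\end{abstract}

\section{Introduction}

This article is devoted to the direct and inverse scattering transform for the
operator
\begin{equation}
L=i\partial_y+\partial_x^2-u(x,y)
\end{equation}
with a real potential that does not decay along finitely many rays in the
plane. The interest in such potentials comes from the KPI equation
\begin{equation}\label{kp}
u_t=6uu_x-u_{xxx}+3v_y,\qquad v_x=u_y,
\end{equation}
whose line solitons are of this type. Equation (\ref{kp}) is the compatibility
condition of
\begin{equation}\label{lax}
L\psi=0,\qquad \psi_t=M\psi,\qquad
M=-4\partial_x^3+6u\partial_x+3u_x-3iv .
\end{equation}

For decaying potentials the transform is classical \cite{Man,FA}. One
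constructs the Jost solutions
\begin{equation}
\Phi=e^{i\theta}\chi,\qquad \theta=kx-k^2y+4k^3t,
\end{equation}
with $\chi\to1$ for large $k$, and recovers them from a nonlocal
Riemann--Hilbert problem on the real axis. The rigorous solution of the Cauchy
problem along these lines \cite{Zhou,FS,DLP} uses a small norm assumption.

The extension to potentials with rays was proposed by Boiti, Pempinelli,
Pogrebkov and Prinari. In \cite{tow} they modified the integral equation for
the Jost solutions. In \cite{BPPP} they used B\"acklund transformations to
superimpose $N$ line solitons on a decaying background, and left open the
scattering problem for perturbations of these potentials. Such perturbations
create cuts in the complex $k$-plane \cite{tow,FP}. The resulting direct and
inverse problems were formulated for one soliton in \cite{FP,ext} and for $N$
solitons in \cite{BPP}. As far as we know, the solvability of these inverse
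problems has not been proved, and large perturbations have not been treated.
For KPII, where the spectral operator is different, see \cite{Wu}.

We consider the following class. Let $\lambda_1,\dots,\lambda_N$, $N\ge0$, be
distinct points of the upper half plane and $C$ a positive definite Hermitian
matrix. With the row $\varphi=(e^{i\theta(\lambda_1)},\dots,
e^{i\theta(\lambda_N)})$ put
\begin{equation}\label{Q}
Q=-2\partial_x^2\log\det A,\qquad
A=C+\int_x^\infty\varphi^\dagger\varphi\,dx' .
\end{equation}
This is a multisoliton solution from \cite{BPPP}, where $k$ has the opposite
sign. The matrix $C$ need not be diagonal, and the real parts of the
$\lambda_j$ may coincide. The initial data are $Q+w_0$, where $w_0$ is real and,
for some $\sigma\in(1/2,1]$,
\begin{equation}\label{class}
\partial_x^jw_0,\quad \partial_x^{j-1}\partial_yw_0,\quad
\langle y\rangle^\sigma w_0\ \in L^2(\R^2),\qquad j=0,1,\dots
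\end{equation}
There is no restriction on the size of $w_0$. For instance, it may be the
$x$-derivative of any real Schwartz function, plus any number of lumps.

We use the following result of Guo and Molinet \cite{GM}. If a solution $Q$ of
(\ref{kp}) is bounded with all its derivatives and $s\ge1$, then each $w_0$ in
$E^s=\{w\in L^2_yH^s_x:\ \partial_x^{-1}w_y\in L^2_yH_x^{s-1}\}$ generates a
unique global solution $u=Q+w$ with $w\in C(\R;E^s)$. For
$\mu=\min(\langle y\rangle^\sigma,n)$ the equation gives
\[
\frac d{dt}\int\mu^2w^2=6\int\mu^2Q_xw^2-12\int\mu\mu'w\,\partial_x^{-1}w_y .
\]
So (\ref{class}) persists, and by interpolation
\begin{equation}\label{L1}
w\in C(\R;L^1_yH^s_x)\quad\mbox{for all }s .
\end{equation}

Our main result, Theorem \ref{main}, determines this solution by linear means.
Let $\Gamma^\pm$ be the real axis with a large segment replaced by the upper
or lower semicircle. For $\phi\in C_0^\infty(\R)$ let
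$\widetilde\phi(k)=\int\overline{\Phi(x,0,0,\bar k)}\phi(x)\,dx$. These
functions are computed from the initial data. We prove that, for every
$(x,y,t)$, the function $\chi(x,y,t,\cdot)$ is the only bounded normalized
function, analytic above $\Gamma^+$ and below $\Gamma^-$, such that
\begin{equation}\label{RH}
\int_{\Gamma^+}e^{i\theta}\chi\,\widetilde\phi\,dk
=\int_{\Gamma^-}e^{i\theta}\chi\,\widetilde\phi\,dk
\qquad\mbox{for all }\phi\in C_0^\infty(\R).
\end{equation}
Cuts, poles of any order and singularities on the real axis are all allowed
inside the circle.

Contours that go around the singularities were used in one dimension by Zhou
\cite{Zhou89} and by Bilman and Miller \cite{BM}, and an unbounded contour was
used for KdV by Kotani \cite{Kot}. Relation (\ref{RH}) is a form of the
bilinear identity of the KP hierarchy \cite{DJKM,SW}. The difficulty is to
prove that it propagates in $y$ and $t$. The Jost solutions on the semicircles
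grow exponentially. In such classes the first equation in (\ref{lax}) is ill
posed, and the second is ill posed in one time direction. We obtain the
required uniqueness from a Volterra equation (Lemma \ref{key}), which we derive
by means of the Cauchy--Baker--Akhiezer kernel of Grinevich and Orlov
\cite{GO}.

In Sec.~2 we construct the Jost solutions and prove their completeness. In
Sec.~3 we introduce the spectral data and prove their invariance. In Sec.~4 we
solve the inverse problem and give it a variational form.

We write $z=(x,y)$, $D=-i\partial_x$, $k=k_\Re+ik_\Im$ and
$f^*(k)=\overline{f(\bar k)}$. The spaces $H^s$, $s\in\mathbb Z$, refer to $x$.
The closed half planes $\C^\pm$ are regarded as disjoint and are exchanged by
conjugation. We put $\E^\pm_\rho=\{k\in\C^\pm:|k|\ge\rho\}$. Its boundary
$\Gamma^\pm_\rho$ is oriented from left to right and contains the semicircle
$\gamma_\rho^\pm$. A \emph{line} is a set on which $y$ and $t$ are fixed.
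Proofs are written for $\C^+$. For $\C^-$ they are the same, except that $\Phi$
then decays as $x\to-\infty$.

\section{Jost solutions}

Let $g=\varphi A^{-1}$ and $b_j=g_j\overline{\varphi_j}$. The Darboux formula
\cite{MS,BPPP} states that
\begin{equation}\label{PhiQ}
\Phi_Q=e^{i\theta}\chi_Q,\qquad
\chi_Q=1-i\sum_j\frac{b_j}{k-\bar\lambda_j},
\end{equation}
solves (\ref{lax}) with $u=Q$ and $v=-2\partial_x\partial_y\log\det A$. Let
$\Sigma^+$ be the union of the segments $[\lambda_{j\Re},\lambda_j]$ and
$\Sigma^-$ its conjugate. As in \cite{BPP} we use the Green's function
\begin{equation}\label{green}
\G_k(z,z')=\frac1{2\pi i}\int_{-\sgn(y-y')\infty}^k
\Phi_Q(z,p)\Phi_Q^*(z',p)\,dp,\qquad k\in\C^+\setminus\Sigma^+,
\end{equation}
where the path lies in $\C^+\setminus\Sigma^+$. For $k\in\C^-$ we put
$\G_k=\G_{\bar k}^\dagger$. Let $G_k=e^{-i\theta}\G_ke^{i\theta}$, and let
$G_k(y,y')$ denote the corresponding operator in $x$. The Jost solution is
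defined by
\begin{equation}\label{jost}
\chi=\chi_Q+G_k(w\chi).
\end{equation}
Write $w=w_1w_2$ with $w_1=|w|^{1/2}$, and let $K(k)=w_1G_kw_2$ act in
$L^2(\R^2)$. We call $k$ \emph{regular} if $1-K(k)$ is invertible. Then $\bar k$
is regular too, and
\begin{equation}\label{Gu}
\chi=\chi_Q+G^u_k(w\chi_Q),\qquad
G_k^u=G_k+G_kw_2(1-K)^{-1}w_1G_k .
\end{equation}
We put $\G_k^u=e^{i\theta}G_k^ue^{-i\theta}$. A radius $\rho>\max|\lambda_j|$ is
\emph{admissible} at time $t$ if all points of $\E^\pm_\rho$ are regular.

\begin{Theorem}\label{direct}
For every $T$ some $\rho$ is admissible for all $|t|\le T$. For any such $\rho$
and $|t|\le T$ the following holds.
\begin{enumerate}
\item $\chi$ is continuous in $\E^\pm_\rho$ and analytic in the interior.
For every $s$, $\chi-\chi_Q$ is bounded in $H^s$ uniformly in $y$, $t$ and
$k\in\E^\pm_\rho$. Moreover, $\chi\to1$ as $k\to\pm i\infty$.
\item $\chi$ continues meromorphically to the open half planes cut along
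$\Sigma^\pm$. At regular points it tends to $1$ as $x\to+\infty$ and to
$\prod_j(k-\lambda_j)/(k-\bar\lambda_j)$ as $x\to-\infty$.
\item $\Phi$ solves both equations (\ref{lax}) at all regular points.
\item For $r\ge\rho$ the kernel
\begin{equation}\label{Pi}
\Pi_r(x,x')=\frac1{2\pi}\int_{\gamma^\pm_r}\Phi(x,k)\Phi^*(x',k)\,dk
\end{equation}
defines a bounded operator $H^{-s}\to H^s$ for every $s$, uniformly in $y,t$.
\item On every line and for all $\phi\in C^\infty_0(\R)$,
\begin{equation}\label{compl}
\phi=\frac1{2\pi}\int_{\Gamma^\pm_\rho}\Phi(k)\widetilde\phi(k)\,dk,\qquad
\widetilde\phi(k)=\int\Phi^*(x,k)\phi(x)\,dx .
\end{equation}
\end{enumerate}
\end{Theorem}

The proof consists of five lemmas.

\begin{Lemma}\label{back}
The functions $b_j$, $Q$ and all their derivatives are bounded. The row $g$ and
all its derivatives are bounded in $L^2_x$ uniformly in $y,t$. The function
$\chi_Q$ has the limits in statement 2. On every line,
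$\int\Phi_Q(x,p)\Phi_Q^*(x',p)\,dp=2\pi\delta(x-x')$ for a contour passing above
all $\lambda_j$.
\end{Lemma}

{\sl Proof}. We have $A=C+P^\dagger\Lambda P$, where $P={\rm diag}\,\varphi$ and
$\Lambda_{lm}=i/(\lambda_m-\bar\lambda_l)$ is a positive definite Gram matrix.
Put $Y=PA^{-1}$ and $Z=YP^\dagger$. Then $0\le Z\le\Lambda^{-1}$. Each first
derivative of $Z$ is a polynomial in $Z$, and each first derivative of $Y$ is
$Y$ multiplied by an affine function of $Z$. The rows $g$ and $b$ are the sums
of the rows of $Y$ and $Z$, and $Q=2\partial_x\sum_jb_j$. This proves the first
assertion.

For the second it suffices to bound $Y$ in $L^2_x$. If $\nu_j$ are the ordered
eigenvalues of $C^{-1/2}(A-C)C^{-1/2}$, then
$\|Y\|^2\lesssim\sum_j\nu_j(1+\nu_j)^{-2}$. By the min-max principle
$\nu_j(x+s)\lesssim e^{-cs}\nu_j(x)$ for $s>0$, with $c>0$ and uniformly in
$x,y,t$. The bound follows.

Next, $\Phi_Q(\lambda_j)=(gC)_j$. Also $Z\to0$ as $x\to+\infty$ and
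$Z\to\Lambda^{-1}$ as $x\to-\infty$. In the second limit $\chi_Q$ thus becomes
a rational function vanishing at all $\lambda_j$, which gives the limits.

Finally, $\chi_Q\chi_Q^*-1$ is rational and $O(1/p)$. Its contribution to the
integral vanishes for $x>x'$. For $x<x'$ it is proportional to the sum of the
residues at $\lambda_j$ and $\bar\lambda_j$, which is
$ig(x)(C-C^\dagger)g(x')^\dagger=0$.

\medskip
Thus $\G_k(y+0,y)-\G_k(y-0,y)=-i$, and $\G_k$ is a Green's function of $L_Q$,
the operator with potential $Q$.

\begin{Lemma}\label{bound}
The operators $G_k(y,y')$, their $t$-derivatives and their repeated commutators
with $\partial_x$ are bounded in $L^2(\R)$, uniformly in $y\ne y'$, $t$ and $k$
outside any neighborhood of $\Sigma^+$. In particular they are uniformly
bounded in every $H^s$.
\end{Lemma}

{\sl Proof}. Let first $k_\Im\ne\lambda_{j\Im}$ for all $j$. Move the path in
(\ref{green}) to the horizontal line through $k$. This line contributes
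\begin{equation}\label{hor}
\Bigl(1-i\sum_jb_j(D+k-\bar\lambda_j)^{-1}\Bigr)\,G^0_k(y,y')\,
\Bigl(1+i\sum_j(D+k-\lambda_j)^{-1}\bar b_j\Bigr),
\end{equation}
where
$G^0_k(y,y')=-i\sgn(y-y')\,1_{(y-y')D<0}\,e^{-i(y-y')(D^2+2kD)}$ is a
contraction.

The pole $\lambda_j$ is crossed when $k_\Im<\lambda_{j\Im}$ and
$(k_\Re-\lambda_{j\Re})(y-y')>0$. It then contributes a kernel of modulus at most
\[
|(gC)_j(z)g_j(z')|\,e^{k_\Im s},\qquad s=x-x'-2\lambda_{j\Re}(y-y').
\]
The part $s<0$ is Hilbert--Schmidt by Lemma \ref{back}. For $s>0$ we use
\[
(gC)_j(z)\overline{g_j(z')}=\chi_Q(z,\lambda_j)\overline{b_j(z')}\,
e^{i\theta(z,\lambda_j)-i\theta(z',\lambda_j)} .
\]
It bounds the kernel by a multiple of $e^{-(\lambda_{j\Im}-k_\Im)s}$, and Young's
inequality applies. Altogether
\[
\|G_k(y,y')\|\lesssim1+\sum_j|k_\Im-\lambda_{j\Im}|^{-1}.
\]
The derivatives $\partial_t$ and $\partial_x+\partial_{x'}$ fall only on $b$ and
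$g$, so they obey the same estimate.

The singular terms can be removed by analyticity. Matrix elements of these
operators between functions in $C_0^\infty$ are analytic off $\Sigma^+$. Let
$k_{0\Im}=\lambda_{j\Im}$, and take a square of small side $2\delta$ centered at
$k_0$. A matrix element multiplied by $(k-k_0)^2-\delta^2$ is bounded on the
boundary of the square. The maximum principle gives the bound near $k_0$.

\begin{Lemma}\label{fred}
For $k\in\C^+\setminus\Sigma^+$ the operator $K$ is compact, norm continuous in
$(k,t)$ and analytic for $k_\Im>0$. For $|t|\le T$ and large $|k|$, the inverse
$(1-K)^{-1}$ exists and is uniformly bounded. On any set where this inverse is
bounded and $k$ stays away from $\Sigma^+$, the operators $G^u_k(y,y')$ are
uniformly bounded in every $H^s$.
\end{Lemma}

{\sl Proof}. By Lemma \ref{bound}, $\|K\|$ is bounded by a multiple of the
product of the norms of $w_1,w_2$ in $L^2_yL^\infty_x$. By (\ref{L1}), these
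functions are continuous in $t$ with values in the closure of $C_0^\infty$ in
that space. In proving compactness, continuity and convergence to zero we may
therefore assume $w_1,w_2\in C_0^\infty$.

Let the real and imaginary parts of $e(\xi)=\xi^2+2k\xi$ be monotone on an
interval $I$ not containing $0$. Arc length on $e(I)$ is then a Carleson measure
with an absolute constant. The Carleson embedding theorem, or Plancherel's
theorem if $k$ is real, gives
\begin{equation}\label{kato}
\sup_x\int_{y\xi<0}\Bigl|\int_Ie^{ix\xi-iye(\xi)}h(\xi)\,d\xi\Bigr|^2dy
\lesssim\int_I\frac{|h(\xi)|^2}{|\xi+k|}\,d\xi .
\end{equation}
By Minkowski's inequality in $y'$, the frequencies $|\xi|>n$ in (\ref{hor})
therefore contribute $O(n^{-1/2})$ to $K$, locally uniformly in $k$ off the
lines $k_\Im=\lambda_{j\Im}$. The other frequencies and the residues contribute
bounded kernels of compact support, continuous in $k$. This proves compactness
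and continuity off these lines, and analyticity extends both to the lines.

Split $K=K_>+K_<$ according to the sign of $y-y'$. Let $k_\Re\ge0$ and let $|k|$
be large. Then $K_<$ contains no residues and involves only $\xi>0$, where
$|\xi+k|\ge|k|$. So $\|K_<\|\to0$ as $|k|\to\infty$ by (\ref{kato}). The operator
$K_>$ is of Volterra type, and $\|K_>^n\|\le c^n/(n-1)!$ with $c$ independent of
$k$. Hence $(1-K)^{-1}$ is uniformly bounded. For $k_\Re\le0$ the two parts
exchange roles.

The last assertion follows for $s=0$ from (\ref{Gu}). For $s>0$ it follows by
induction, on commuting $\partial_x$ with $G_k^u=G_k+G_kwG_k^u$. For $s<0$ it
follows by duality from the bound for $\bar k$.

\begin{Lemma}\label{time}
If $k$ is regular on a compact time interval, then $\Phi_t=M\Phi$ there in the
sense of distributions.
\end{Lemma}

{\sl Proof}. Let $J_\epsilon$ be a mollifier in $y$ composed with the projection
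on $|D|\ge\epsilon$, and let $w^\epsilon=J_\epsilon w$. By (\ref{L1}) and the
equation, $w^\epsilon$, $\partial_x^{-1}w^\epsilon$ and all their derivatives in
$x,y$ belong to $C^1_tL^1_yH^s$. The function $Q+w^\epsilon$ satisfies (\ref{kp})
with the error
\[
r^\epsilon=3\partial_x\bigl[J_\epsilon(2Qw+w^2)-2Qw^\epsilon-(w^\epsilon)^2\bigr].
\]
Both $r^\epsilon$ and $w^\epsilon-w$ tend to zero in $C_tL^1_yH^s$. For small
$\epsilon$ the point $k$ is thus regular for $w^\epsilon$, and
$\chi^\epsilon-\chi_Q\in C^1_tL^\infty_yH^s$.

The kernel (\ref{green}) is a superposition of products of solutions, and $M_Q$
is skew-symmetric. Hence $\G_k$ commutes with $\partial_t-M_Q$. Integration by
parts also shows that $\G_kL_Q\psi=\psi$ if $e^{-i\theta}\psi\in W^{1,1}_yH^2$.
This applies to $\psi=(M^\epsilon-M_Q)\Phi^\epsilon$. Therefore
\[
\Psi:=(\partial_t-M^\epsilon)\Phi^\epsilon=\G_kF,\qquad
F=(\partial_t-M_Q)(w^\epsilon\Phi^\epsilon)-L_Q\psi,
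\]
with $e^{-i\theta}F\in L^1_yH^s$. A direct computation gives
$[\partial_t-M^\epsilon,L^\epsilon]=-r^\epsilon$. Hence
$F=L_Q\Psi=w^\epsilon\Psi+r^\epsilon\Phi^\epsilon$. So $e^{-i\theta}\Psi$ solves
(\ref{jost}) for $w^\epsilon$ with $\chi_Q$ replaced by
$G_k(r^\epsilon\chi^\epsilon)$, and it tends to zero in $L^\infty_yH^s$. It remains
to let $\epsilon\to0$.

\begin{Lemma}\label{proj}
Along any path of regular points in $\C^+\setminus\Sigma^+$,
\begin{equation}\label{diff}
\G^u_{k_2}(z,z')-\G^u_{k_1}(z,z')=\frac1{2\pi i}\int_{k_1}^{k_2}
\Phi(z,k)\Phi^*(z',k)\,dk .
\end{equation}
Statement 4 of the theorem holds, and $\Pi_r\to1$ as $r\to\infty$, weakly in
$L^2$.
\end{Lemma}

{\sl Proof}. By (\ref{green}), $\partial_k\G_k=(2\pi i)^{-1}\Phi_Q\otimes\Phi_Q^*$.
If $w$ has compact support, then
$\partial_k\G_k^u=(1+\G_k^uw)\,\partial_k\G_k\,(1+w\G_k^u)$, which gives
(\ref{diff}). In general we approximate $w$ in $L^1_yH^1$. The path remains
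regular, and both sides converge on test functions.

In particular $\Pi_r=i(\G^u_r-\G^u_{-r})(y,y)$, where
\[
\G^u_r-\G^u_{-r}=(1+\G^u_rw)(\G_r-\G_{-r})(1+w\G^u_{-r}).
\]
The middle factor is an integral over $[-r,r]$ plus the residues at $\lambda_j$.
By Lemma \ref{back} it maps $H^{-s}$ to $H^s$, uniformly in $y,y'$. Lemma
\ref{fred} now gives statement 4.

As $r\to+\infty$, the operators $\G_r(y,y')$ converge strongly and boundedly in
$L^2$ to a kernel that vanishes for $y<y'$. The limiting integral equation is
of Volterra type. By the resolvent identity and dominated convergence,
$\G_r^u(y,y')\to0$ strongly for $y<y'$. This includes $y=y'-0$, since the
evolution in $y$ is unitary. Similarly $\G^u_{-r}(y'+0,y')\to0$. The jump of
$\G^u_{-r}$ is $-i$, so $\Pi_r\to1$. The operator $\Pi_r$ for $\C^-$ is the adjoint
of that for $\C^+$.

\medskip
{\sl Proof of Theorem \ref{direct}}. The existence of $\rho$, the continuity and
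analyticity of $\chi$, and the bounds follow from (\ref{Gu}) and Lemma
\ref{fred}. As $k\to i\infty$ we have $\chi_Q\to1$, and $G_k(y,y')\to0$ strongly
for $y\neq y'$. Hence $\chi\to1$ by dominated convergence. Statement 2 follows
from the analytic Fredholm theorem and Lemma \ref{back}. Statements 3 and 4
follow from (\ref{jost}) and Lemmas \ref{time} and \ref{proj}. Finally,
integration by parts shows that $\widetilde\phi$ decays rapidly on
$\Gamma^\pm_\rho$. Deform $\gamma_r^\pm$ in $\Pi_r\phi$ to the part $|k|\le r$ of
$\Gamma^\pm_\rho$ and let $r\to\infty$. This gives (\ref{compl}).

\section{Spectral data}

For a bounded measurable function $f$ on $\Gamma_\rho^\pm$ put
\begin{equation}
\psi^\pm_f=\int_{\Gamma^\pm_\rho}\Phi(k)f(k)\,dk .
\end{equation}
The real rays contribute an element of $H^{-2}$. This follows from (\ref{PhiQ})
and the estimate
$\|e^{ikx}m\|_{H^{-2}}\lesssim\langle k\rangle^{-2}\|m\|_{H^2}$ for $m=\chi-\chi_Q$.
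The semicircle contributes a smooth function. This function and its
derivatives are square integrable near $x=\pm\infty$, because the corresponding
norms of $\Phi(k)$ are $O(|k_\Im|^{-1/2})$. At the other end it may grow like
$e^{\rho|x|}$.

On each line we define the \emph{spectral data} as the set of linear relations
among the Jost solutions and their Gram form:
\begin{equation}\label{data}
\mathcal R=\{(f^+,f^-):\ \psi^+_{f^+}=\psi^-_{f^-}\},\qquad
\mathcal F(f)=\|\psi_f^+\|^2_{L^2(\R)}\in[0,\infty].
\end{equation}

\begin{Theorem}\label{inv}
Let $\rho_0$ be admissible at $t=0$ and let $\rho>\rho_0$. Then $\rho$ is
admissible at all times, and $\mathcal R$ and $\mathcal F$ do not depend on $y$
and $t$.
\end{Theorem}

If the factor $e^{4ik^3t}$ is omitted from $\Phi$, the theorem says that the data
evolve by multiplication of $f$ by this factor.

Until Lemma \ref{radius} we take $|t|\le T$ and $\rho$ from Theorem \ref{direct}.
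Let $\tau$ denote $y$ or $t$, the other variable being fixed. If $\tau=t$, we
choose $y$ in the set of full measure on which
$\partial_x^{-1}w_y\in L^2_{t,\rm loc}H^s$ for all $s$ and Lemma \ref{time} holds
for all $k$. Any two lines can be joined by three such steps.

In both cases (\ref{lax}) reads $\psi_\tau=\mathcal M\psi$ with $\mathcal M$
skew-symmetric. By the usual energy estimates it has a propagator $V(\tau,s)$
that is unitary in $L^2$ and bounded in every $H^n$. By duality, every solution
that is locally bounded in some $H^{-n}$ is given by $V$. If $\psi$ and
$\bar\eta$ are solutions, then
\begin{equation}\label{flux}
\partial_\tau(\eta\psi)=\partial_xJ(\eta,\psi).
\end{equation}
Here $J=i(\eta\psi_x-\eta_x\psi)$ for $\tau=y$, and
$J=-4(\eta\psi_{xx}-\eta_x\psi_x+\eta_{xx}\psi)+6u\eta\psi$ for $\tau=t$.

The kernel (\ref{Pi}) satisfies $\partial_\tau\Pi_r=[\mathcal M,\Pi_r]$ on test
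functions, and $\Pi_r$ is bounded in every $H^n$. Hence
\begin{equation}\label{comm}
\Pi_r(\tau)V(\tau,s)=V(\tau,s)\Pi_r(s).
\end{equation}

Fix a smooth function $\zeta(x)$ that vanishes near $-\infty$ and equals $1$ for
$x\ge x_1$.

\begin{Lemma}\label{cauchy}
On every line there is a function $\omega(k,l)$ of two distinct points of
$\E_\rho^+$, not both real, with the following properties. It is analytic in the
interior, apart from a simple pole $i/(k-l)$, and
\begin{equation}\label{om}
\omega(k,l)=\left\{\begin{array}{ll}
\int(1-\zeta)\Phi^*(k)\Phi(l)\,dx,&k_\Im>l_\Im,\\[2pt]
-\int\zeta\,\Phi^*(k)\Phi(l)\,dx,&k_\Im<l_\Im,
\end{array}\right.
\end{equation}
\begin{equation}\label{omt}
\partial_\tau\omega(k,l)=\int\zeta'J(\Phi^*(k),\Phi(l))\,dx .
\end{equation}
For bounded $k,l$ we have $|\omega|\lesssim(k_\Im+l_\Im)^{-1}|k-l|^{-1}$. For
$l_\Im>0$, the function $e^{i\theta(x_1,y,t,k)}\omega(k,l)$ decays faster than any
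power as $k\to\infty$ in $\E^+_\rho$, locally uniformly in $l$.
\end{Lemma}

{\sl Proof}. At fixed $t$ the form $\Phi^*(k)\Phi(l)\,dx+J\,dy$ is closed by
(\ref{flux}). It decays exponentially in an open half plane of directions,
determined by the vector $n=((l-k)_\Im,-(l^2-k^2)_\Im)\ne0$. Let $\Omega(z,k,l)$ be
its primitive that vanishes at infinity in these directions, and put
$\omega=\int\zeta'\Omega\,dx$.

Locally in $(k,l)$ we may integrate along a fixed direction, so $\Omega$ is
analytic. If $k_\Im\ne l_\Im$ we may integrate along the $x$-axis. This gives
(\ref{om}) and (\ref{omt}), and the latter extends by continuity. Integration
along $n$ gives
\[
\bigl|\partial_x^j\bigl(e^{i\theta(k)-i\theta(l)}\Omega\bigr)\bigr|
\lesssim(1+|k|+|l|)/|n| .
\]
For bounded $k,l$ we have $|n|\gtrsim(k_\Im+l_\Im)|k-l|$. For fixed nonreal $l$ and
large $k$ we have $|n|\gtrsim1$. This proves the first estimate, and the second
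follows by integration by parts in $x$.

The first estimate shows that the singularity at $k=l$ is at most a simple pole.
Its residue is found from (\ref{om}) with $l=k+i\epsilon$, since
$\chi^*(k)\chi(l)\to1$ as $x\to+\infty$.

\medskip
For $l_\Im>\rho$, formula (\ref{compl}) extends by approximation to
$\phi=\zeta\Phi(l)$. It gives
\begin{equation}\label{cut}
\zeta\Phi(l)=-\frac1{2\pi}\int_{\Gamma^+_\rho}\Phi(k)\omega(k,l)\,dk .
\end{equation}

The next lemma is the central step.

\begin{Lemma}\label{key}
Let $f$ be bounded and $\psi(\tau)=\int_{\gamma^+_\rho}\Phi(\tau,l)f(l)\,dl$. If
$\psi(\tau_0)\in H^{-n}$ for some $n$, then
$\psi(\tau)=V(\tau,\tau_0)\psi(\tau_0)$ for all $\tau$.
\end{Lemma}

{\sl Proof}. Fix $r>\rho$. For $l_\Im>r$, formula (\ref{om}) gives
\[
\frac1{2\pi}\int_{\gamma_r^+}\Phi(k)\omega(k,l)\,dk=-\Pi_r\bigl(\zeta\Phi(l)\bigr).
\]
Since $\Pi_r$ is bounded, the right-hand side is analytic for all $l_\Im>0$,
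$|l|\ge\rho$. When $l$ crosses $\gamma_r^+$ inwards, the pole of $\omega$ produces the
jump $\Phi(l)$. So for $l\in\gamma_\rho^+$ the integral equals
$\Phi(l)-\Pi_r(\zeta\Phi(l))$. Put
$F(k,\tau)=\int_{\gamma^+_\rho}\omega(k,l)f(l)\,dl$. As $(k_\Im+l_\Im)^{-1}$ is
integrable on $\gamma^+_r\times\gamma^+_\rho$, we obtain
\begin{equation}\label{F1}
\frac1{2\pi}\int_{\gamma_r^+}\Phi(k)F(k)\,dk=\psi-\Pi_r(\zeta\psi).
\end{equation}

For $k_\Im>\rho$, again by (\ref{om}),
\begin{equation}\label{F2}
F(k,\tau)=\int(1-\zeta)\Phi^*(k)\psi\,dx .
\end{equation}
At $\tau=\tau_0$ the right-hand side is a pairing of $H^n$ with $H^{-n}$, and is
analytic for all $k_\Im>0$, $|k|>\rho$. So at $\tau_0$ formula (\ref{F2}) holds on
$\gamma_r^+$. The $H^n$ norm of $(1-\zeta)\Phi^*(k)$ is $O(k_\Im^{-1/2})$, so we may
substitute it into (\ref{F1}). This gives $\psi(\tau_0)=\Pi_r\psi(\tau_0)$. In
particular $\psi(\tau_0)$ belongs to every $H^s$.

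Let $\psi_1=V(\tau,\tau_0)\psi(\tau_0)$ and $d=\psi-\psi_1$. By (\ref{comm}),
$\Pi_r\psi_1=\psi_1$. For $k\in\gamma_r^+$ put
\[
E(k,\tau)=F(k,\tau)-\int(1-\zeta)\Phi^*(k)\psi_1\,dx .
\]
Then $E(k,\tau_0)=0$, and $\partial_\tau E=\int\zeta'J(\Phi^*(k),d)\,dx$ by
(\ref{flux}) and (\ref{omt}). From (\ref{F1}),
\begin{equation}\label{F3}
d=\frac1{2\pi}\int_{\gamma_r^+}\Phi(k)E(k)\,dk+\Pi_r(\zeta d).
\end{equation}

Let $\mathcal A(x,\tau;x',s)=(2\pi)^{-1}\int_{\gamma_r^+}\Phi(x,\tau,k)
\Phi^*(x',s,k)\,dk$, and let $\mathcal B(x,\tau;x',s)$ be the kernel of
$\Pi_r(\tau)V(\tau,s)$. By Theorem \ref{direct}, both kernels are smooth in
$x,x'$, with derivatives locally bounded in all four variables. As a function
of $(x',s)$, the conjugate of $\mathcal B$ is a solution that lies in every $H^n$.
The function $\zeta d$ also lies in every $H^n$, and $d(\tau_0)=0$. So
(\ref{flux}) gives
\[
\Pi_r(\zeta d)(x,\tau)=-\int_{\tau_0}^\tau ds\int\zeta'J(\mathcal B,d)\,dx' .
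\]
Inserting this and the formula for $\partial_\tau E$ into (\ref{F3}), we obtain
\begin{equation}\label{volt}
d(x,\tau)=\int_{\tau_0}^\tau ds\int\zeta'(x')\,
J\bigl((\mathcal A-\mathcal B)(x,\tau;\cdot,s),d(\cdot,s)\bigr)(x')\,dx' .
\end{equation}
The form $J$ contains at most two derivatives. Differentiate (\ref{volt}) up to
twice in $x$, and apply Gronwall's inequality to the $C^2$ norm of $d$ on the
support of $\zeta'$. It follows that $d=0$ on this support, and then everywhere
by (\ref{volt}).

\begin{Corollary}\label{prop}
If $\psi^\pm_f$ belongs to some $H^{-n}$ on one line, then on any other line it is
obtained by applying the propagators $V$.
\end{Corollary}

{\sl Proof}. The contribution of the real rays is a solution bounded in
$H^{-2}$, so it is given by $V$. Lemma \ref{key} applies to the remaining part.

\begin{Lemma}\label{radius}
If $\rho_0$ is admissible at $t=0$, then at every time all $k$ with $|k|>\rho_0$
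are regular.
\end{Lemma}

{\sl Proof}. We begin with real $k$. By Lemma \ref{fred}, the set of times at
which all real $k$ with $|k|\ge\rho_0$ are regular is open. Let $I$ be its
component containing $0$. For $t\in I$ and $k\ge\rho_0$, Lemma \ref{proj} and its
proof give
\[
\G^u_k(y-0,y)=\frac i{2\pi}\int_k^\infty\Phi(p)\otimes\Phi^*(p)\,dp .
\]
As in (\ref{comm}), this operator evolves in $t$ by conjugation with $V$. So its
$L^2$ norm is constant. All other values $\G^u_k(y_1,y_2)$ are obtained from it,
or from $\G^u_k(y+0,y)=\G^u_k(y-0,y)-i$, by multiplication with unitary
propagators. The case $k\le-\rho_0$ is similar. Hence
$(1-K)^{-1}=1+w_1G^u_kw_2$ stays bounded on bounded parts of $I$, and $I=\R$.

Now let $|t|\le T$, and let $\rho>\rho_0$ be admissible on this interval. Let
$\omega_0$ and $\Phi_0$ refer to the line $y=t=0$, where Lemma \ref{cauchy} holds
with $\rho_0$ in place of $\rho$. By (\ref{cut}) and Corollary \ref{prop}, for
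$l_\Im>\rho$,
\[
-\frac1{2\pi}\int_{\Gamma^+_\rho}\Phi(x,y,t,k)\omega_0(k,l)\,dk
=\mathcal V\bigl(\zeta\Phi_0(l)\bigr)(x),
\]
where $\mathcal V$ is a product of propagators. The right-hand side is analytic
for $l_\Im>0$, $|l|>\rho_0$. The integral is analytic in this region off
$\gamma^+_\rho$, and its jump across $\gamma_\rho^+$ is, up to sign,
$\Phi(x,y,t,l)$. Therefore $\Phi$ has no poles in the region. The same argument
in $\C^-$ shows that $\Phi^*$ has none. By (\ref{diff}), the meromorphic function
$G_k^u$ then has no poles there. But $1+w_1G^u_kw_2=(1-K)^{-1}$ has a pole at
every point that is not regular.

\medskip
{\sl Proof of Theorem \ref{inv}}. The first assertion is Lemma \ref{radius}. The
invariance of $\mathcal F$ follows from Corollary \ref{prop} and the unitarity of
$V$. Let $\psi^+_{f^+}=\psi^-_{f^-}$ on one line. The left-hand side is in $H^{-2}$
near $+\infty$ and the right-hand side is in $H^{-2}$ near $-\infty$. So both belong
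to $H^{-2}$. By Corollary \ref{prop} they evolve by the same propagators and
remain equal.

\section{Resolution of the inverse problem}

Fix $\rho$ as in Theorem \ref{inv}. It depends only on the initial data, and we
omit it from the notation. The functions $\widetilde\phi$ and the form
$\mathcal F$ are computed on the line $y=t=0$.

\begin{Theorem}\label{main}
Let $u=Q+w$ be the solution of KPI with data (\ref{Q}), (\ref{class}). For every
$(x,y,t)\in\R^3$ there is exactly one function $\chi(k)$ on $\E^+\cup\E^-$ such that
\begin{enumerate}
\item $\chi$ is bounded, continuous, and analytic in the interior;
\item $\chi(k)\to1$ as $k\to+i\infty$;
\item $\chi$ satisfies (\ref{RH}).
\end{enumerate}
It is the Jost function $\chi(x,y,t,k)$ of $u$, and in the sense of distributions
\begin{equation}\label{rec}
u=\lim_{k\to+i\infty}2ik\,\partial_x\chi .
\end{equation}
\end{Theorem}

{\sl Proof}. By (\ref{compl}), the restrictions of $\widetilde\phi$ to $\Gamma^\pm$
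form a pair in $\mathcal R$ on the initial line. By Theorem \ref{inv} this holds
on every line, which is (\ref{RH}). Properties 1 and 2 were proved in Theorem
\ref{direct}. Formula (\ref{rec}) follows from
$i\chi_y+\chi_{xx}+2ik\chi_x=u\chi$, since $\chi\to1$ boundedly.

To prove uniqueness, let $m$ be the difference of two solutions at
$(x_0,y_0,t_0)$. Put $h=e^{i\theta(x_0,y_0,t_0,k)}m$, which is bounded on
$\Gamma^\pm$. By (\ref{RH}), the equality of distributions in $x$
\begin{equation}\label{un}
\int_{\Gamma^+}\Phi^*(x,k)h(k)\,dk=\int_{\Gamma^-}\Phi^*(x,k)h(k)\,dk
\end{equation}
holds on the initial line. Its complex conjugate says that $h^*$ defines a pair
in $\mathcal R$. By Theorem \ref{inv}, (\ref{un}) therefore also holds on the line
$(y_0,t_0)$, where the integrand is $e^{ik(x_0-x)}\chi^*m$.

Closing the contours, we see that the left-hand side of (\ref{un}) vanishes for
$x<x_0$ and the right-hand side vanishes for $x>x_0$. So both equal a finite
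combination of derivatives of $\delta(x-x_0)$. Test the left-hand side against
$\zeta\Phi(l)$, with $x_1<x_0$ and $l_\Im>\rho$. By Lemma \ref{cauchy} the result is
$-\int_{\Gamma^+}h(k)\omega(k,l)\,dk=2\pi h(l)$. Hence, with constants $c_j$
independent of $l$,
\[
m(l)=\sum_{j=0}^nc_j(il+\partial_x)^j\chi(x,y_0,t_0,l)\Big|_{x=x_0}.
\]
As $l\to i\infty$, the $j$-th term is $c_j(il)^j(1+o(1))$, while $m(l)\to0$. So all
$c_j$ vanish. Thus $m=0$ in $\E^+$, and both sides of (\ref{un}) are zero. Testing
the right-hand side against $(1-\zeta)\Phi(l)$, with $\zeta=0$ for $x\le x_0+1$ and
$l_\Im<-\rho$, gives $m=0$ in $\E^-$ in the same way.

\medskip
The inverse problem can also be solved by minimizing the form $\mathcal F$.

\begin{Theorem}\label{var}
For $l_\Im>\rho$ and all $(x,y,t)$,
\begin{equation}\label{dir}
\Delta(x,y,t):=\int_x^\infty|\Phi(x',y,t,l)|^2\,dx'=\inf_f\mathcal F(f).
\end{equation}
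Here $f$ is meromorphic in $\E^+$ and continuous up to the boundary, its only
pole is a simple pole at $l$ with residue $1/(2\pi i)$, and
$e^{i\theta(x,y,t,k)}f(k)=O(k^{-2})$ as $k\to\infty$ in $\E^+$.
\end{Theorem}

{\sl Proof}. By Theorem \ref{inv} we may compute $\mathcal F$ on the line $(y,t)$.
For $x'>x$ we close the contour and get $\psi^+_f(x')=\Phi(x',l)$. Hence
$\mathcal F(f)\ge\Delta$. Conversely, let $0\le\zeta\le1$ increase from $0$ to $1$
on $[x-\epsilon,x]$. By Lemma \ref{cauchy}, $f=-\omega(\cdot,l)/2\pi$ satisfies the
conditions of the theorem. By (\ref{cut}), $\mathcal F(f)=\|\zeta\Phi(l)\|^2$, which
tends to $\Delta$ as $\epsilon\to0$.

\medskip
The function $\Delta$ is the one that generates the binary B\"acklund
transformation in \cite{BPPP}. By (\ref{flux}) it gives
$\Phi_x/\Phi=(\Delta_{xx}-i\Delta_y)/(2\Delta_x)$ wherever $\Phi\ne0$.

The data (\ref{data}) extend those used in \cite{BPPP}. For a small decaying
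potential the contours can be moved to the real axis. The form $\mathcal F$ is
then the Gram form of the boundary values of the Jost solutions, and
$\mathcal R$ is the usual nonlocal jump relation. For $w=0$, the relations
\[
\Phi_Q(\lambda_m)=i\sum_jC_{jm}\mathop{\rm res}_{k=\bar\lambda_j}\Phi_Q(k)
\]
of the discrete spectrum become elements of $\mathcal R$ when both sides are
written as integrals over the circle. In general the cuts, the poles and the
real singularities of the Jost solutions all enter through the values of
$\widetilde\phi$ on the circle. For this reason no assumption on them was
needed, even in the decaying case $N=0$.

We have treated only rays that come from solitons. Rays with general one
dimensional profiles have nonzero reflection coefficients, and would require a
substitute for the Green's function (\ref{green}). We have also not
characterized which relations $\mathcal R$ arise from potentials of the class
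(\ref{class}).

\end{document}
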